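\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\F{\mathbb{F}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cC{\mathcal{C}}
\def\bx{{\rm Box}}

\begin{document}

\title{Polynomial bounds in quadratic Fourier analysis\\ on finite abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an inverse theorem for the $U_3$ norm with polynomial bounds on every finite abelian group. If $|f|\leq 1$ and $\|f\|_{U_3}\geq\delta$, then $f$ has correlation at least $(\delta/2)^C$ with a $1$-bounded $1$-Lipschitz function of a quadratic nil-morphism into a Heisenberg nil-manifold of dimension $O(\log(2/\delta))$. The constants do not depend on the group, and the order of the dimension is best possible. As a consequence, every $1$-bounded function is the sum of a part with $U_3$ norm at most $\epsilon$ and a structured part whose complexity is polynomial in $1/\epsilon$.
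\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the quantitative side of the quadratic theory developed by Szegedy in \cite{Sz}. He showed that on an arbitrary finite abelian group the $U_3$ norm is governed by certain algebraic maps into two step nil-manifolds. His proof passes through an ultra product and gives no bounds. Our goal is to show that the bounds are polynomial, uniformly in the group.

Let $A$ be a finite abelian group. We write $\T=\R/\Z$, $e(t)=e^{2\pi it}$ and $\hat A={\rm Hom}(A,\T)$. For complex functions on $A$ let
$$(f,g)=\E_x f(x)\overline{g(x)},\qquad \Delta_hf(x)=f(x+h)\overline{f(x)},$$
$$\|f\|_{U_3}^8=\E_{x,h_1,h_2,h_3}\Delta_{h_1}\Delta_{h_2}\Delta_{h_3}f(x).$$
The letter $C$ stands for an absolute constant which may change from line to line. Implied constants are absolute unless a subscript is shown.

\begin{definition}[Szegedy \cite{Sz}] Let $N$ be a two step nilpotent Lie group with center $Z$, and let $\Gamma$ be a discrete co-compact subgroup. A {\bf quadratic nil-morphism} is a map $\psi:A\to N/\Gamma$ which satisfies
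$$\psi(a+b)=\chi_a(b)\,n_a\,\psi(b)\qquad(a,b\in A)$$
with suitable elements $n_a\in N$ and homomorphisms $\chi_a:A\to Z$.
\end{definition}

We need only one family of nil-manifolds. Let $N_n=\R^n\times\R^n\times\T$ with the multiplication
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+y\cdot x'),$$
and let $\Gamma_n=\Z^n\times\Z^n\times\{0\}$. The center of $N_n$ is $\T$. The {\bf Heisenberg manifold} $M_n=N_n/\Gamma_n$ has dimension $2n+1$. It inherits the right invariant Riemannian metric $|dx|^2+|dy|^2+(dz-x\cdot dy)^2$. A {\bf Heisenberg product} is a finite, possibly empty, Riemannian product of such manifolds. A complex function on it is called {\bf admissible} if it is bounded by $1$ and $1$-Lipschitz. With this normalization the only measure of complexity is the dimension.

\begin{theorem}[Polynomial structure theorem]\label{struct} Let $f$ be a function on a finite abelian group $A$ with $|f|\leq1$, and let $0<\epsilon\leq 1$. In both statements below, $\psi$ is a quadratic nil-morphism from $A$ to a Heisenberg product $M$ and $\phi$ is admissible on $M$.
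\begin{enumerate}
\item There is a decomposition $f=g+\phi\circ\psi$ with $\|g\|_{U_3}\leq\epsilon$ and $\dim M\leq(2/\epsilon)^C$.
\item Given $F:\Z_{\geq0}\to(0,1]$, put $k_0=0$ and $k_{i+1}=2k_i+\lceil(2/F(k_i))^C\rceil$. For some $i\leq 8/\epsilon^2$ there is a decomposition $f=h+g+\phi\circ\psi$ with
$$\dim M\leq k_i,\qquad\|h\|_2\leq\epsilon,\qquad\|g\|_{U_3}\leq F(k_i),\qquad\|g\|_\infty\leq2.$$
\end{enumerate}
\end{theorem}

In \cite{Sz} the inverse theorem is deduced from the structure theorem. We go in the opposite direction, and the next statement is our main result.

\begin{theorem}[Polynomial inverse theorem]\label{inverse} For every $0<\delta\leq1$ there is an integer $n\leq C\log(2/\delta)$ with the following property. If $A$ is any finite abelian group, $|f|\leq 1$ and $\|f\|_{U_3}\geq\delta$, then there are a quadratic nil-morphism $\psi:A\to M_n$ and an admissible function $\phi$ on $M_n$ such that
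$$|(f,\phi\circ\psi)|\geq(\delta/2)^C.$$
\end{theorem}

The constant function $\delta$ shows that the correlation can not be better than polynomial. The value of $n$ is also optimal up to a constant factor, even if we give up all control of the correlation.

\begin{theorem}[Sharpness of the dimension]\label{sharp} Let $m,n$ be positive integers with $n<(m-3)/8$, and let $\eta>0$. There is a function $f$ on a finite abelian group $A$ with $|f|\leq1$ and $\|f\|_{U_3}\geq2^{-m}$ such that $|(f,\phi\circ\psi)|<\eta$ for every quadratic nil-morphism $\psi:A\to M_n$ and every admissible $\phi$.
\end{theorem}

Let us compare Theorem \ref{inverse} with earlier work. Building on Gowers \cite{Go}, Green and Tao \cite{GT} proved an inverse theorem for groups of odd order, using locally quadratic phases on Bohr sets of rank $(2/\delta)^{C}$. They also gave a version with nil-sequences for cyclic groups. Jamneshan and Tao \cite{JT} covered all finite abelian groups. Their nil-manifolds have dimension $(2/\delta)^C$ and their correlation is $\exp(-(2/\delta)^C)$. The work of Sanders \cite{Sa} leads to quasi-polynomial bounds. The closest result is due to Raghavan \cite{Ra}. For groups of odd order he obtains the Bohr set form with rank $\log^{1+o(1)}(1/\delta)$, and with radius and correlation $\exp(-\log^{1+o(1)}(1/\delta))$. Corollary \ref{bohr} removes the $o(1)$ from all three bounds, and it removes the condition on the order.

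Polynomial bounds were proved for $\F_p^n$ by Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}, with constants depending on $p$. For norms of higher order, which we do not treat, see \cite{CGS,GP,LSS}.

\begin{remark} We do not prove the polynomial Freiman--Ruzsa conjecture over $\Z$. The point is that Theorem \ref{inverse} does not need it. A function with Lipschitz constant $e^{O(d)}$ in dimension $O(d)$ can distinguish $e^{O(d^2)}$ cells. So if the doubling constant is $e^d$, then we can afford to lose $e^{O(d^2)}$ in the size of a progression, as long as its rank is $O(d)$ and only $e^{O(d)}$ translates are used.
\end{remark}

\begin{remark} The structure theorem of \cite{Sz} also asserts that the three parts are almost orthogonal. We do not pursue this here. Our nil-morphisms lift to polynomial maps (Remark \ref{poly}), so the functions $\phi\circ\psi$ are also nil-sequences of degree two in the usual sense.
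\end{remark}

We close the introduction with an outline of the proof and the sources of its ingredients. Put $d=C\log(2/\delta)$.

\medskip

\noindent{\bf Step 1.~(reduced variables)} We condition a random variable, at a small cost, so that its iterated sums grow slowly. Minimizing a penalized entropy functional and testing it with the fibring inequality is the method of \cite{GGMT1}. Raghavan \cite{Ra} used it to control growth. The inequality that we extract resembles the lemma of Petridis \cite{Pe}.

\medskip

\noindent{\bf Step 2.~(counting generators)} We bound the span of a reduced variable modulo every prime at once. For this we apply the entropic Balog--Szemer\'edi--Gowers lemma, as in the endgame of \cite{GGMT1}, to random linear forms. Bounding a rank by reduction modulo a prime follows Green, Manners and Tao \cite{GMT}.

\medskip

\noindent{\bf Step 3.~(linearizing the frequencies)} The dominant frequencies of the functions $\Delta_hf$ form an approximate homomorphism. A Fourier argument in the spirit of \cite{Ch,Ra,Sa} describes it with $O(d^{5/4})$ generators. Step 2 lowers this number to $O(d)$.

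\medskip

\noindent{\bf Step 4.~(building the nil-morphism)} We carry out the symmetry argument of \cite{GT} with only polynomial losses, and integrate on a lattice extension of $A$ as in \cite{JT}. Finally we show that $f$, divided by the resulting quadratic phase, correlates on the whole of $A$ with a Lipschitz function of $O(d)$ characters.

\section{Entropy and approximate homomorphisms}

\subsection{Variables with side information}

By a {\bf variable} we mean a random element $X$ of an abelian group, taking finitely many values, together with another random element called its {\bf side information}. All that matters is the distribution of the conditional law of $X$, which is a random probability measure. A variable is {\bf ordinary} if its side information is trivial.

Independence of variables includes their side information, and a sum carries the side information of all its terms. {\it Every entropy $H$ and mutual information $I$ is conditioned on the side information of the variables involved.} Independent variables remain independent under this conditioning, so the usual inequalities apply.

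We write $S_NX$ for the sum of $N$ independent copies of $X$, and $aX$ for the dilate of $X$ by $a$. Using independent copies of the two arguments we define
$$c(X,W)=H(X+W)-H(W)=I(X;X+W),\qquad\sigma(X)=c(X,X).$$

\begin{lemma}\label{calc} For independent variables and a homomorphism $\pi$ we have:
\begin{enumerate}
\item[(i)] $c(X,W+V)\leq c(X,W)$ and $c(\pi X,\pi W)\leq c(X,W)$,
\item[(ii)] $c(X,V)\leq c(X,W)+c(W,V)$,
\item[(iii)] $c(X+Y,W)=c(X,Y+W)+c(Y,W)\leq c(X,W)+c(Y,W)$,
\item[(iv)] $c(X+Y,W+V)\leq c(X,W)+c(Y,V)$,
\item[(v)] $c(-2X,X)\leq6\sigma(X)$.
\end{enumerate}
Part (iv) also holds if $X$ and $Y$ are dependent and have common side information.
\end{lemma}

\begin{proof} Part (i) is data processing, and it gives (iii). Part (ii) follows from $H(X+V)\leq H(X+W+V)\leq H(W+V)+c(X,W)$. By data processing, the left side of (iv) is at most $H(X+W,Y+V)-H(W)-H(V)$, which is at most the right side.

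From (ii), (iv) and (iii) we get $c(2X,X)\leq c(2X,S_2X)+c(S_2X,X)\leq4\sigma(X)$. For independent copies, the entropic Ruzsa triangle inequality
$$H(X'-X)+H(X'')\leq H(X'+X'')+H(X+X'')$$
gives $c(-X,X)\leq2\sigma(X)$. Now (v) follows from (ii) with $W=-X$.
\end{proof}

Let $D_RX=\sum_{0\leq j<R}(-2)^jX_j$, where the $X_j$ are independent copies of $X$. The base $-2$ spares us negative digits. The sums $\sum_{j<R}\epsilon_j(-2)^j$ with $\epsilon_j\in\{0,1\}$ are $2^R$ consecutive integers, and they include every integer of absolute value at most $2^{R-2}$.

\begin{lemma}\label{digits} We have $H(D_{R+1}X)\leq H(D_RX)+6\sigma(X)$ for $R\geq1$, and $c(aX,X)\leq C\sigma(X)\log a$ for integers $a\geq2$.
\end{lemma}

\begin{proof} By Lemma \ref{calc}(i), $H(D_{R+1}X)-H(D_RX)=c((-2)^RX,D_RX)\leq c(-2X,X)$. Write $a$ with $R=O(\log a)$ digits. Then $c(aX,D_RX)\leq R\sigma(X)$ by (iv), while $c(D_RX,X)\leq\sigma(X)+H(D_RX)-H(X)\leq6R\sigma(X)$. Apply (ii).
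\end{proof}

\subsection{Reduced variables}

From now on $\tau=1/24$.

\begin{definition} A variable $X$ is {\bf reduced} if
$$c(S_2\pi X,S_2W)\leq2^\tau c(\pi X,W)$$
for every homomorphism $\pi$ and every variable $W$ in the target of $\pi$.
\end{definition}

A homomorphism defined on a subgroup extends to the whole group once its target is enlarged. Hence this notion does not depend on the ambient group. It is also unaffected if $X$ is translated by a function of its side information.

\begin{lemma}\label{growth} Homomorphic images and independent sums of reduced variables are reduced. If $X$ is reduced and $N$ is a power of two, then
$$c(S_NX,S_NW)\leq N^\tau c(X,W),\qquad\sigma(S_NX)\leq N^\tau\sigma(X),$$
$$H(S_NX)\leq H(X)+CN^\tau\sigma(X),\qquad c(X,S_NX)\leq CN^{\tau-1}\sigma(X).$$
\end{lemma}

\begin{proof} The claim on images is clear, and the claim on sums follows from the identity in Lemma \ref{calc}(iii). Thus each $S_NX$ is reduced, and induction gives the first inequality. The second is its case $W=X$, and the third follows by telescoping. For the last one, note that $c(X,S_kX)$ decreases in $k$, and that its sum over $N/2\leq k<N$ is $\sigma(S_{N/2}X)$ when $N\geq2$.
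\end{proof}

\begin{lemma}\label{reduce} Every ordinary variable $X_0$ can be given side information in such a way that the resulting variable $X$ is reduced and
$$\sigma(X)\leq\sigma(X_0),\qquad 0\leq H(X_0)-H(X)\leq C\sigma(X_0).$$
In particular $c(Y,X)\leq c(Y,X_0)+C\sigma(X_0)$ for every $Y$.
\end{lemma}

\begin{proof} Let $\eta=2^\tau-1$. A choice of side information is described by a probability measure on the simplex of distributions on the range of $X_0$, whose barycenter is the law of $X_0$. These measures form a weakly compact set, and $\sigma(X)-\eta H(X)$ is continuous on it. Let $X$ be a minimizer. Comparison with $X_0$ gives the displayed bounds. The last assertion follows because $H(Y+X)\leq H(Y+X_0)$.

Given $\pi$ and $W$, let $X^*$ be obtained from $X$ by revealing also $\pi X+W$ and the side information of $W$. By the chain rule,
$$H(X^*)=H(X)-c(\pi X,W),$$
$$H(S_2X^*)\leq H(S_2X\mid S_2\pi X+S_2W)=H(S_2X)-c(S_2\pi X,S_2W).$$
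Subtracting, and using the minimality of $X$, we get
$$c(S_2\pi X,S_2W)-c(\pi X,W)\leq\sigma(X)-\sigma(X^*)\leq\eta\,c(\pi X,W).\qedhere$$
\end{proof}

\subsection{Random linear forms}

In this part $X$ is a reduced variable in a finite vector space over $\F_p$, and $\sigma=\sigma(X)$. We need the following estimate, with a constant that does not depend on $p$.

\begin{proposition}\label{span} $H(S_NX)\leq H(X)+C\sigma\log p$ for every $N$.
\end{proposition}

We use the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT1} in the following form. Let $(Y,Y')$ be a pair of possibly dependent ordinary variables, and let $Y_z$ be $Y$ conditioned on $Y+Y'=z$. If $z$ is distributed as $Y+Y'$, then
\begin{equation}\label{bsg}
\E_z\,\sigma(Y_z)\leq3I(Y;Y')+2H(Y+Y')-H(Y)-H(Y').
\end{equation}
(In \cite{GGMT1} the left side is written with the Ruzsa distance between $Y_z$ and $z-Y_z$, which equals $\sigma(Y_z)$.)

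Let $L$ be the least power of $4$ with $2^L\geq p$, and put $g_R(N)=H(S_ND_RX)=H(D_RS_NX)$.

\begin{lemma}\label{forms} Let $T\geq2$ be a power of two. Put $R=\min(T^2,L)$, $M=T^6$ and $E=\sigma RM^\tau/T$. Then $g_R(64M)\leq g_R(M)+CM^\tau E$.
\end{lemma}

\begin{proof} We define distributions $\nu_0,\dots,\nu_T$ on $\F_p$ with $\nu_{t+1}=\nu_t*\nu_t$. If $R=L$, then $\nu_0$ is uniform and we put $R'=R$. Otherwise $\nu_0$ is the image of the uniform distribution on $\Z\cap[-2^R,2^R]$ and we put $R'=R+T+2$. In both cases $R'-R\leq2R/T$, and the following hold.
\begin{enumerate}
\item[(a)] Each $\nu_t$ is symmetric, and for $0\leq i<R$ its total variation distance from its shift by $(-2)^i$ is at most $1/2$.
\item[(b)] Each point of the support of $\nu_t$ can be written with $R'$ digits in base $-2$.
\end{enumerate}

Let $n=T^5$ and fix independent copies $X_1,\dots,X_{2n}$ of $X$. A {\bf form of type $t$} is a variable
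$$\ell=X'+X''+\sum_{a=1}^{2n}r_aX_a.$$
The coefficients $r_a$ are independent with law $\nu_t$, and they belong to the side information. Different forms share the $X_a$. Each form has its own independent coefficients and its own two independent copies $X',X''$ of $X$, which we call private.

\medskip

\noindent{\it The entropy of a form.} By (b) we have $\ell=\sum_{j<R'}(-2)^jV_j$ where, given the coefficients, each $V_j$ is a sum of at most $2n+2$ independent copies of $X$. Lemmas \ref{calc} and \ref{growth} give
$$c(\ell,D_{R'}S_MX)\leq R'(2n+2)\,c(X,S_MX)\leq CE.$$
Hence $H(\ell)\leq g_{R'}(M)+CE$. Lemmas \ref{digits} and \ref{growth} now yield
\begin{equation}\label{formbound}
H(\ell)\leq g_R(M)+CE\leq H(X)+CTE.
\end{equation}
On the other hand, because of the private copies, the entropy of $\ell$ given any other forms is at least $H(X)$.

\medskip

\noindent{\it Forms absorb $X$.} Let $\cL$ be a collection of fewer than $4T^2$ forms, and let $\ell$ be a further form. Write $\ell|\cL$ for $\ell$ with $\cL$ added to its side information. We claim that
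\begin{equation}\label{absorb}
c((-2)^iX,\,\ell|\cL)\leq CE/T^2\qquad(0\leq i<R).
\end{equation}
Let $q=|\cL|+1$. The vector $(\cL,\ell)$ is the sum $\Lambda+\Lambda'$ of two independent copies of $\Lambda_n$, where $\Lambda_k=\Lambda_0+\sum_{a\leq k}v_aX_a$. Here $\Lambda_0$ consists of $q$ private copies of $X$, and the $v_a\in\F_p^q$ are independent with a common law $\nu$, which is a product of measures $\nu_t$. The increments $H(\Lambda_{k+1})-H(\Lambda_k)=\E_{v\sim\nu}\,c(vX,\Lambda_k)$ decrease in $k$. By (\ref{formbound}) and subadditivity,
$$\E_{v\sim\nu}\,c(vX,\Lambda)\leq\frac{H(\Lambda_n)-qH(X)}{n}\leq\frac{CqTE}{n}\leq\frac{CE}{T^2}.$$
Let $u=(0,\dots,0,(-2)^i)$. By (a) the measure $v\mapsto\min(\nu(v),\nu(u-v))$ has mass at least $1/2$. Draw $v$ from its normalization. The laws of $v$ and $u-v$ are both bounded by $2\nu$, so Lemma \ref{calc}(iv) gives
$$c(uX,\Lambda+\Lambda')\leq\E\,c(vX,\Lambda)+\E\,c((u-v)X,\Lambda')\leq CE/T^2.$$
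By the chain rule the left side equals the left side of (\ref{absorb}).

\medskip

\noindent{\it Two almost independent forms.} For $0\leq j\leq T$ let $\cL_j$ consist of $j$ forms of each type. Let $h(j,t)=H(\ell|\cL_j)$, where $\ell$ is a further form of type $t$. All these numbers lie in $[H(X),H(X)+CTE]$.

Choose $j,t\in\{0,\dots,T-1\}$ uniformly and independently, and let $\ell,\ell'$ be two further forms of type $t$. Add $j$, $t$ and $\cL_j$ to the side information. Telescoping in $j$ gives
$$I(\ell;\ell')\leq\E_{j,t}\bigl(h(j,t)-h(j+1,t)\bigr)\leq CE.$$
The sum $\ell+\ell'$ is a form of type $t+1$ plus two more private copies of $X$. So (\ref{absorb}) with $i=0$ and telescoping in $t$ give
$$H(\ell+\ell')-H(\ell)\leq\E_{j,t}\bigl(h(j,t+1)-h(j,t)\bigr)+CE\leq CE.$$
Since $H(\ell)=H(\ell')$, adding these two estimates shows that $I(\ell;\ell+\ell')\leq CE$.

Let $\omega$ denote the value of $\ell+\ell'$ together with all the side information, and let $W_\omega$ be the ordinary variable obtained by conditioning $\ell$ on $\omega$. Then
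\begin{equation}\label{three}
\E H(W_\omega)\leq g_R(M)+CE,\qquad\E\sigma(W_\omega)\leq CE,\qquad\E c(D_RX,W_\omega)\leq CE.
\end{equation}
The first bound follows from (\ref{formbound}) and the second from (\ref{bsg}). The third average is at most $c(D_RX,\ell|\cL_j)+I(\ell;\ell+\ell')$. This is at most $CRE/T^2+CE$ by (\ref{absorb}) and Lemma \ref{calc}(iii), and $R\leq T^2$.

\medskip

\noindent{\it Conclusion.} Let $W'_\omega$ be the reduced variable which Lemma \ref{reduce} produces from $W_\omega$. Put $N=64M$. As $D_RX$ is also reduced, Lemma \ref{growth} gives
\begin{align*}
g_R(N)&\leq H(S_NW'_\omega)+c(S_ND_RX,S_NW'_\omega)\\
&\leq H(W_\omega)+CN^\tau\bigl(\sigma(W_\omega)+c(D_RX,W_\omega)\bigr).
\end{align*}
Average over $\omega$ and use (\ref{three}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{span}] In Lemma \ref{forms} the number $R$ divides $L$, so $D_LX$ is a sum of $L/R$ independent dilates of $D_RX$. By Lemma \ref{calc}(i) and (iv),
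\begin{align*}
g_L((2T)^6)-g_L(T^6)&=c(S_{63M}D_LX,S_MD_LX)\\
&\leq\frac LR\bigl(g_R(64M)-g_R(M)\bigr)\leq C\sigma LT^{-1/2}.
\end{align*}
Sum over $T=2,4,8,\dots$. Since $g_L(64)\leq H(X)+C\sigma L$ and $g_L$ is increasing, we obtain $H(S_NX)\leq g_L(N)\leq H(X)+C\sigma L$ for all $N$.
\end{proof}

\subsection{The number of generators}

\begin{proposition}\label{rank} Let $\pi$ be a homomorphism from a finitely generated abelian group $U$ to a finite abelian group. Let $\cG\subseteq U$ be a non-empty set on which $\pi$ is injective, and assume that $|\cG+\cG|\leq K|\cG|$. Then there is a subgroup $U_1\leq U$ such that some coset of $U_1$ contains at least $K^{-C}|\cG|$ elements of $\cG$, and $U_1\cap\ker\pi$ is generated by at most $C\log K$ elements.
\end{proposition}

\begin{proof} Let $X_0$ be uniform on $\cG$, so that $\sigma(X_0)\leq\log K$. Take $X$ from Lemma \ref{reduce}. Let $U_1$ be generated by those differences $x-x'$ for which, with positive probability, both $x$ and $x'$ lie in the support of the conditional law of $X$. The side information determines $X_0$ modulo $U_1$ almost surely. Thus $X_0$ modulo $U_1$ has entropy at most $H(X_0)-H(X)\leq C\log K$, which gives the required coset. Translating by a function of the side information, we may assume that $X$ takes values in $U_1$.

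Fix a prime $p$, and let $\bar X$ be the image of $X$ in $U_1/pU_1$. By the definition of $U_1$, each non-trivial Fourier coefficient of the conditional law of $\bar X$ has mean square less than $1$. Hence the conditional law of $S_N\bar X$ tends to the uniform law in mean square. Proposition \ref{span} gives
$$\log|U_1/pU_1|\leq H(\bar X)+C\log K\log p.$$
If $X'$ is an independent copy of $X$, then both $X$ and $X+pX'$ determine $\bar X$. So by Lemma \ref{digits},
$$H(\bar X)\leq c(X,pX)=H(X\mid pX)+c(pX,X)\leq H(X\mid pX)+C\log K\log p.$$
Write $G[p]$ for the kernel of multiplication by $p$ in a group $G$. Given $pX$ and the side information, $X$ lies in a known coset of $U_1[p]$ and is determined by $\pi X$. Therefore $H(X\mid pX)\leq\log|\pi(U_1[p])|$.

Put $A_1=\pi(U_1)$ and $\Sigma_1=U_1\cap\ker\pi$. The snake lemma gives an exact sequence
$$U_1[p]\to A_1[p]\to\Sigma_1/p\Sigma_1\to U_1/pU_1\to A_1/pA_1\to0.$$
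Since $|A_1[p]|=|A_1/pA_1|$, we get
$$|\Sigma_1/p\Sigma_1|=|U_1/pU_1|\,/\,|\pi(U_1[p])|\leq p^{C\log K}.$$
This finishes the proof, because the least number of generators of $\Sigma_1$ is $\max_p\dim\Sigma_1/p\Sigma_1$.
\end{proof}

\subsection{Approximate homomorphisms}

A list $\alpha=(\alpha_1,\dots,\alpha_r)$ in $\hat A$ is a homomorphism $A\to\T^r$. Following \cite{JT} we consider the group
$$A_\alpha=\{(a,x)\in A\times\R^r~|~\alpha(a)=x\bmod\Z^r\}$$
with its projections $\pi:A_\alpha\to A$ and $\theta:A_\alpha\to\R^r$. The kernel of $\pi$ is $\Z^r$, with standard basis $e_1,\dots,e_r$. The {\bf standard lift} of $a\in A$ is $\tilde a=(a,\{\alpha(a)\})$, where $\{\alpha(a)\}\in[0,1)^r$. For a list $\beta$ in an abelian group put
$$\bx(\beta,M)=\Bigl\{\sum n_i\beta_i~\Big|~n_i\in\Z,~|n_i|\leq M\Bigr\}.$$

\begin{proposition}\label{hom} Let $A,B$ be finite abelian groups and let $d\geq1$. Let $P\subseteq A$ have density at least $e^{-d}$. Assume that the graph $\cG$ of $\gamma:P\to B$ satisfies $|\cG+\cG|\leq e^d|\cG|$. Then there are a list $\alpha$ in $\hat A$ and a list $\beta$ in $B$, both of length $O(d)$, and a homomorphism $\Phi:A_\alpha\to B$ such that
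$$\gamma(h)-\Phi(\tilde h)\in\bx(\beta,e^{O(d)})$$
for at least $e^{-O(d)}|A|$ elements $h\in P$.
\end{proposition}

We may assume that $d$ exceeds a large absolute constant. We first prove a statement in which the number of generators is too big.

\begin{lemma}\label{crude} Under the hypotheses of Proposition \ref{hom} there are $h_0\in P$, a set $P_1\subseteq P-h_0$ of density $e^{-O(d)}$, a map $\gamma_1:A\to B$ and a list $\lambda$ of $m=O(d^{5/4})$ elements of $B$ with the following properties. We have $\gamma_1(0)=0$, we have $\gamma_1(h)=\gamma(h+h_0)-\gamma(h_0)$ on $P_1$, and
$$\gamma_1(h)+\gamma_1(h')-\gamma_1(h+h')\in\bx(\lambda,1)\qquad(h,h'\in A).$$
\end{lemma}

\begin{proof} Let $X_0$ be uniform on $\cG$, with law $\mu_0$. Take $X$ from Lemma \ref{reduce}, and let $\mu$ be its conditional law. For $u\in\hat A\times\hat B$ put $\hat\mu(u)=\sum_x\mu(x)e(u(x))$ and $w(u)=\E|\hat\mu(u)|^2$. Let $N$ be the power of two in $[d^6,2d^6)$. With an independent copy of $X_0$ we have
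$$H(X_0+S_NX)\leq H(S_NX)+c(X_0,X)\leq\log|A|+O(d^{5/4}).$$
A distribution with entropy $H$ has collision probability at least $e^{-H}$. So Jensen's inequality and Parseval's identity give
$$\sum_u|\hat\mu_0(u)|^2w(u)^N\geq|B|\,e^{-O(d^{5/4})}.$$
As $\cG$ is a graph, $\sum_\zeta|\hat\mu_0(\zeta,\xi)|^2=|A|/|P|\leq e^d$ for each $\xi\in\hat B$. Let $u_\xi=(\zeta,\xi)$ maximize $w$ for the given $\xi$. Then $\E_\xi w(u_\xi)^N\geq e^{-D}$ with $D=O(d^{5/4})$. Since $(1-d^{-4})^N\leq e^{-d^2}$, the set
$$\Xi=\{\xi\in\hat B~|~w(u_\xi)\geq1-d^{-4}\}$$
has density at least $e^{-D}/2$.

The function $\|v\|=(\E_{\xi\in\Xi}|e(u_\xi(v))-1|^2)^{1/2}$ on $A\times B$ is even and subadditive. The non-negative quantities $\E_{x,x'\sim\mu}\|x-x'\|^2$ and $\log|\cG|-H(\mu)$ have means at most $2d^{-4}$ and $Cd$. By Markov's inequality we can fix $\mu$ so that they are at most $6d^{-4}$ and $3Cd$. Then for some $x_0=(h_0,\gamma(h_0))\in\cG$ the set
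$$\cG_1=\{v\in\cG-x_0~|~\|v\|\leq4d^{-2}\}$$
satisfies $\mu(\cG_1+x_0)\geq1/2$. It follows that $H(\mu)\leq\log2+\frac12\log|\cG_1|+\frac12\log|\cG|$, and so $|\cG_1|\geq e^{-O(d)}|A|$. Let $\gamma_1:P_1\to B$ be the map whose graph is $\cG_1$.

If a set has density $y\leq1/2$, then its union with a random translate has expected density $2y-y^2\geq3y/2$. Hence there are $t_1,\dots,t_s\in A$ with $s=O(d)$ such that $P_1+\sum_i\{0,t_i\}$ has density greater than $1/2$. Consequently every $h\in A$ can be written as $h_1+h_2+\sum k_it_i$ with $h_1,h_2\in P_1$ and $0\leq k_i\leq2$. For $h\notin P_1$ fix such a representation and put $\gamma_1(h)=\gamma_1(h_1)+\gamma_1(h_2)$.

Let $Y$ be the set of all values $\gamma_1(h)+\gamma_1(h')-\gamma_1(h+h')$. Let $l=\lfloor d^{3/2}\rfloor$, and let $Y_l$ be the set of sums of at most $l$ elements of $Y$. For each $b\in Y_l$ there are integers $|k_i|\leq4l$ with
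$$\Bigl\|(0,b)-\sum k_i(t_i,0)\Bigr\|\leq24\,l\,d^{-2}\leq1/4.$$
If $b$ and $b'$ have the same integers $k_i$, then $|\E_{\xi\in\Xi}\,e(\xi(b-b'))|\geq1/2$. By Parseval's identity this leaves at most $8e^D$ possibilities for $b-b'$. Thus $|Y_l|\leq8e^D(8l+1)^s\leq e^{O(d^{5/4})}$.

Let $\lambda$ be a maximal list in $Y$ with distinct subset sums, and let $m$ be its length. Then $2^{\min(m,l)}\leq|Y_l|$, so $m=O(d^{5/4})$. Maximality gives $Y\subseteq\bx(\lambda,1)$.
\end{proof}

The next lemma keeps the short relations among the $\lambda_i$ and forgets the others. It is a Euclidean variant of the usual procedure for making a progression proper (compare \cite{TV}).

\begin{lemma}\label{proper} For every list $\lambda$ of $m\geq1$ elements of $B$ there are a finitely generated abelian group $\Sigma$ and homomorphisms $\kappa:\Sigma\to B$ and $\vartheta:\Sigma\to\R^m$ such that
\begin{enumerate}
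\item[(a)] every element of $\bx(\lambda,1)$ equals $\kappa(s)$ for some $s$ with $|\vartheta(s)|\leq m$,
\item[(b)] if $\kappa(s)=0$ and $|\vartheta(s)|\leq4m$, then $s=0$,
\item[(c)] for each $R\geq0$, at most $(2R+4m^2+1)^m$ elements satisfy $|\vartheta(s)|\leq R$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $\Lambda$ be the kernel of the map $\Z^m\to B$ given by $\lambda$. For as long as possible, choose $z_i\in\Lambda$ whose distance from the real span of $z_1,\dots,z_{i-1}$ lies in $(0,4m]$. Let $V$ be the real span of all the $z_i$. Put $\Sigma=\Z^m/(\Lambda\cap V)$. Let $\kappa$ be induced by $\lambda$, and let $\vartheta$ be induced by the orthogonal projection to $V^\perp$.

Part (a) is clear, and (b) holds because the process has stopped. Rounding the coefficients of the $z_i$ in reverse order shows that each point of $V$ is within $2m^2$ of $\Lambda\cap V$. So an element with $|\vartheta(s)|\leq R$ has a representative of length at most $R+2m^2$. This proves (c).
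\end{proof}

We also use a property of LLL-reduced bases due to Babai \cite{Ba}. Every lattice of rank $k$ in a Euclidean space has a basis $b_1,\dots,b_k$ such that
\begin{equation}\label{lll}
|x_i|\,|b_i|\leq3^k\Bigl|\sum_jx_jb_j\Bigr|\qquad(x\in\R^k,~1\leq i\leq k).
\end{equation}

\begin{proof}[Proof of Proposition \ref{hom}] Apply Lemmas \ref{crude} and \ref{proper}, adding a zero to $\lambda$ if it is empty. Let $s(h,h')\in\Sigma$ be the unique element with $|\vartheta(s(h,h'))|\leq m$ which $\kappa$ maps to $\gamma_1(h)+\gamma_1(h')-\gamma_1(h+h')$. By (b), $s$ is symmetric, $s(0,h)=0$, and
$$s(h,h')+s(h+h',h'')=s(h,h'+h'')+s(h',h'').$$
Hence $U=A\times\Sigma$ is an abelian group under
$$(h,v)+(h',v')=(h+h',\,v+v'+s(h,h')).$$
It has the three homomorphisms
$$\pi(h,v)=h,\qquad\Phi_0(h,v)=\gamma_1(h)+\kappa(v),\qquad\vartheta(h,v)=\vartheta(v)+\E_{h'}\vartheta(s(h,h')).$$
To check the last one, average the cocycle identity over $h''$. Note that $|\vartheta(h,0)|\leq m$.

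Since $s(h,h')$ is determined by its image under $\kappa$, the sumset of $P_1\times\{0\}$ in $U$ has at most $|\cG+\cG|$ elements. Proposition \ref{rank} gives a subgroup $U_1$ and a set $P_2\subseteq P_1$ of density $e^{-O(d)}$ such that $P_2\times\{0\}$ lies in one coset of $U_1$. The index of $\pi(U_1)$ in $A$ is $e^{O(d)}$. After adjoining $O(d)$ generators to $U_1$ we may therefore assume that $P_2\times\{0\}\subseteq U_1$ and $\pi(U_1)=A$. Each adjoined element costs at most one new generator of $\Sigma_1=U_1\cap\Sigma$, so $\Sigma_1$ still has $O(d)$ generators.

By (c), $\vartheta(\Sigma_1)$ is a lattice and $\Sigma_1\cap\ker\vartheta$ is finite. Choose $s_1,\dots,s_k\in\Sigma_1$ such that the vectors $b_i=\vartheta(s_i)$ form a basis satisfying (\ref{lll}). Choose generators $s_{k+1},\dots,s_r$ of the factors in a cyclic decomposition of $\Sigma_1\cap\ker\vartheta$, with $r=O(d)$. Let $L_i=\lceil1/|b_i|\rceil$ for $i\leq k$, and let $L_i$ be the order of $s_i$ for $i>k$. The sums $\sum n_is_i$ with $0\leq n_i<L_i$ are distinct, and their images under $\vartheta$ have length at most $r$. So (c) gives
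\begin{equation}\label{volume}
\sum_i\log L_i\leq m\log(2r+4m^2+1)=O(d^2).
\end{equation}

Write $A$ as a direct sum of cyclic groups with generators $a_l$ of order $q_l$. Lift $a_l$ to $u_l\in U_1$, write $q_lu_l=\sum_in_{li}s_i$, and define $\alpha_i\in\hat A$ by $\alpha_i(a_l)=n_{li}/q_l$. The group $A_\alpha$ is generated by $\Z^r$ and the elements $y_l=(a_l,(n_{li}/q_l)_i)$, subject only to the relations $q_ly_l=\sum_i n_{li}e_i$. Hence there is a homomorphism $J:A_\alpha\to U_1$ with $J(e_i)=s_i$ and $J(y_l)=u_l$. It satisfies $\pi\circ J=\pi$. Moreover $\vartheta(J(a,x))=\sum_{i\leq k}x_ib_i$, since both sides are homomorphisms to $\R^m$ and they agree on the finite index subgroup $\Z^r$. Put $\Phi=\Phi_0\circ J$.

For $h\in P_2$ we can write $(h,0)-J(\tilde h)=\sum n_is_i$, with $0\leq n_i<L_i$ for $i>k$. Applying $\vartheta$ we find
$$\vartheta(h,0)=\sum_{i\leq k}\bigl(n_i+\{\alpha_i(h)\}\bigr)b_i.$$
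By (\ref{lll}) it follows that $|n_i|\leq1+3^kmL_i$ for all $i$. Applying $\Phi_0$ we find $\gamma_1(h)-\Phi(\tilde h)=\sum n_i\kappa(s_i)$.

Expand each $n_i$ in base $\lceil e^d\rceil$. This takes $O(1+d^{-1}\log L_i)$ digits, and by (\ref{volume}) the total number of digits is $O(d)$. Let $\beta$ consist of the corresponding elements $\lceil e^d\rceil^j\kappa(s_i)$. Then $\gamma_1(h)-\Phi(\tilde h)\in\bx(\beta,\lceil e^d\rceil)$ on $P_2$. Finally, $\tilde h+\tilde h_0-\widetilde{h+h_0}\in\{0,1\}^r$. So after adding $\gamma(h_0)-\Phi(\tilde h_0)$ and the $\Phi(e_i)$ to $\beta$, the conclusion holds on $P_2+h_0$.
\end{proof}

\section{The quadratic theory}

\subsection{Nil-morphisms from quadratic functions}

\begin{definition} A {\bf quadratic triple} $(\alpha,\beta,Q)$ of rank $r$ consists of homomorphisms $\alpha,\beta:A\to\T^r$ and a function $Q:A_\alpha\to\T$ such that
$$\partial Q(y,y')=Q(y+y')-Q(y)-Q(y')$$
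is bilinear, and $Q(y+k)=Q(y)+k\cdot\beta(\pi y)$ for all $y\in A_\alpha$ and $k\in\Z^r$.
\end{definition}

For such a triple $Q$ vanishes on $\Z^r$, and $\partial Q(y,k)=k\cdot\beta(\pi y)$.

\begin{lemma}\label{nilmor} Let $(\alpha,\beta,Q)$ be a quadratic triple of rank $r$. For $a\in A$ choose $y\in A_\alpha$ above $a$ and $v\in\R^r$ above $\beta(a)$. Then $\psi(a)=(\theta(y),v,Q(y))\Gamma_r$ defines a quadratic nil-morphism $\psi:A\to M_r$.
\end{lemma}

\begin{proof} Changing $y$ and $v$ by integer vectors $k$ and $l$ multiplies $(\theta(y),v,Q(y))$ on the right by $(k,l,0)$. So $\psi$ is well defined. Fix $a,y,v$ and put $n_a=(\theta(y),v,Q(y))$. The homomorphism $y'\mapsto\partial Q(y,y')-v\cdot\theta(y')$ from $A_\alpha$ to $\T$ vanishes on $\Z^r$. Hence it equals $\chi_a\circ\pi$ for some $\chi_a\in\hat A$. The multiplication rule of $N_r$ now gives $\psi(a+b)=\chi_a(b)n_a\psi(b)$.
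\end{proof}

\begin{remark}\label{poly} The pairs $(y,v)$ in the lemma form an abelian group which maps onto $A$. On this group the map $(y,v)\mapsto(\theta(y),v,Q(y))\in N_r$ has constant central second derivatives. So it is a polynomial map of degree at most two which lifts $\psi$.
\end{remark}

\subsection{The commutator form}

In this part and the next two, $f$ is as in Theorem \ref{inverse} and $d=C\log(2/\delta)$ with $C$ large. We start from an argument of Gowers, given for all finite abelian groups in \cite[Section 5]{GT}. It provides a set $P\subseteq A$ of density at least $e^{-d}$ and a map $\gamma:P\to\hat A$, whose graph $\cG$ has $|\cG+\cG|\leq e^d|\cG|$, such that
\begin{equation}\label{freq}
|\E_x\Delta_hf(x)e(-\gamma(h)(x))|\geq e^{-d}\qquad(h\in P).
\end{equation}
Apply Proposition \ref{hom} with $B=\hat A$, and replace $P$ by the subset on which its conclusion holds.

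On several occasions we will {\bf enlarge} $\alpha$ by $O(d)$ characters. The new group $A_\alpha$ maps onto the old one, compatibly with $\pi$, with the standard lifts and with the old coordinates of $\theta$. We pull back all functions along this map and keep their names. The current length of $\alpha$ is denoted by $r$, and we may assume $r\geq1$.

Let $\cD(M)$ be the set of characters of $A_\alpha$ of the form $y\mapsto t\cdot\theta(y)\bmod1$ with $t\in[-M,M]^r$. Each $\alpha_i\circ\pi$ lies in $\cD(1)$. Every character of $A_\alpha$ lies in $\xi\circ\pi+\cD(1)$ for some $\xi\in\hat A$, as one sees by matching its values on $\Z^r$.

Define bilinear forms on $A_\alpha$ by
$$b(y,y')=\Phi(y)(\pi y'),\qquad\omega(y,y')=b(y,y')-b(y',y).$$
Enlarge $\alpha$ by the characters $\Phi(e_i)$ and by the list $\beta$ of Proposition \ref{hom}, whose name is now free. Then
\begin{equation}\label{linear}
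\gamma(h)\circ\pi-b(\tilde h,\cdot)\in\cD(e^{O(d)})\quad(h\in P),\qquad b(e_i,\cdot)\in\cD(1)\quad(1\leq i\leq r).
\end{equation}
Let $U(\rho)$ be the finite set $\{y\in A_\alpha~|~\|\theta(y)\|_\infty\leq\rho\}$.

\begin{lemma}\label{bias} There is a number $\rho$ with $e^{-O(d)}\leq\rho\leq1/2$ such that every probability measure $\mu$ on $U(\rho)$ satisfies
$$\E_{y_1,y_2\sim\mu}\bigl|\E_{y'\sim\mu}\,e(\omega(y_1-y_2,y'))\bigr|\geq\rho.$$
\end{lemma}

\begin{proof} Let $y,y'$ be independent with law $\mu$, and write $a=\pi y$, $a'=\pi y'$. Shift $x$ by $a$ in (\ref{freq}) and use the Cauchy--Schwarz inequality. We get
$$\E_x|\E_y\Delta_hf(x+a)e(-\gamma(h)(a))|^2\geq e^{-2d}\qquad(h\in P).$$
By (\ref{linear}) we can replace $\gamma(h)(a)$ by $b(\tilde h,y)$ with an error of $e^{O(d)}\rho$. So if $\rho\leq e^{-Cd}$, then positivity gives
$$\E_{h,x\in A}\E_{y,y'}\,\Delta_hf(x+a)\overline{\Delta_hf(x+a')}\,e(-b(\tilde h,y-y'))\geq\eta,$$
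where $\eta=e^{-O(d)}$ does not depend on $\rho$ or $\mu$.

Substitute $h=k-a-a'$ with $k$ uniform in $A$. The elements $\tilde h$ and $\tilde k-y-y'$ differ by an integer vector with entries at most $2$ in absolute value. By (\ref{linear}) we can replace the first by the second with an error of $O(r^2\rho)$. The factors involving $f$ become
$$f(x+k-a')\,\overline{f(x+a)}\;\overline{f(x+k-a)}\,f(x+a').$$
Furthermore $b(\tilde k-y-y',y-y')$ equals $\omega(y,y')$ plus terms which depend on only one of $y,y'$. Take $\rho=e^{-O(d)}$ so small that the error is at most $\eta/2$ and $\rho\leq\eta^2/4$. Fixing suitable $x$ and $k$, we obtain functions $g_1,g_2$ bounded by $1$ with
$$|\E_{y,y'}\,g_1(y)g_2(y')e(-\omega(y,y'))|\geq\eta/2.$$
The Cauchy--Schwarz inequality in $y'$ completes the proof.
\end{proof}

\begin{lemma}\label{few} There is a set $\cF$ of at most $2/\rho$ characters of $A_\alpha$ such that $\omega(y,\cdot)\in\cF+\cD(e^{O(d)})$ for every $y\in U(\rho/2)$.
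\end{lemma}

\begin{proof} Let $\epsilon=\rho/(2r+2)$, and let $s(t)=\sin(\pi\epsilon t)/(\pi\epsilon t)$ be the Fourier transform of the uniform density on $[-\epsilon/2,\epsilon/2]$. Let $w\geq0$ be the continuous function on $\R^r$ with $\hat w(t)=\prod_is(t_i)^{2r+2}$. It is supported on $[-\rho/2,\rho/2]^r$ and $w(0)>0$. Let $\mu_0$ be the probability measure on $U(\rho/2)$ proportional to $w\circ\theta$.

For a character $\chi$ of $A_\alpha$, Poisson summation on the cosets of $\Z^r$ gives
$$\sum_yw(\theta(y))e(-\chi(y))=|A|\sum_{t\,:\;t\cdot\theta=\chi}\hat w(t).$$
For $\chi=0$ the last sum is at least $1$. For every $\chi$ the vectors $t$ in the sum lie in one coset of $\Z^r$. If $\chi\notin\cD(\epsilon^{-2})$, then each of them has a coordinate with $|s(t_i)|\leq\epsilon$, and so $\hat w(t)\leq\epsilon^{2r}\prod_is(t_i)^2$. The sum of $s^2$ over any coset of $\Z$ is $1/\epsilon$. Hence
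\begin{equation}\label{decay}
|\E_{y\sim\mu_0}e(\chi(y))|\leq\epsilon^r\leq\rho/2\qquad(\chi\notin\cD(\epsilon^{-2})).
\end{equation}

Take a maximal family $z_1,\dots,z_m\in U(\rho/2)$ with $\omega(z_i-z_j,\cdot)\notin\cD(2\epsilon^{-2})$ for $i\neq j$. Let $\mu$ be the convolution of $\mu_0$ with the uniform measure on this family. Then $\mu$ also satisfies (\ref{decay}). For independent $y_1,y_2\sim\mu$ the event $\omega(y_1-y_2,\cdot)\in\cD(\epsilon^{-2})$ has probability at most $1/m$. Indeed, once everything else is fixed, it occurs for at most one choice of the summand $z_i$ in $y_1$. Lemma \ref{bias} gives $\rho\leq1/m+\rho/2$. By maximality we can take $\cF=\{\omega(z_i,\cdot)\}$.
\end{proof}

\begin{lemma}\label{global} After enlarging $\alpha$ by $O(d)$ characters we have
\begin{enumerate}
\item[(a)] $\omega(\tilde h,\cdot)\in\cF+\cD(e^{O(d)})$ for every $h\in A$,
\item[(b)] $\omega(y,\cdot)=0$ for every torsion element $y\in A_\alpha$.
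\end{enumerate}
\end{lemma}

\begin{proof} Take a basis $b_1,\dots,b_r$ of the lattice $\theta(A_\alpha)$ satisfying (\ref{lll}). Put $k_i=\max(1,\lfloor\rho/(2r|b_i|)\rfloor)$, so that $k_i|b_i|\geq\rho/(4r)$ and $(k_i-1)|b_i|\leq\rho/(2r)$. Choose $z_i\in A_\alpha$ with $\theta(z_i)=k_ib_i$. For $h\in A$ write $\theta(\tilde h)=\sum n_ib_i$, where $|n_i||b_i|\leq3^r\sqrt r$. Dividing $n_i$ by $k_i$ with remainder, we see that
$$\tilde h\in\bx(z,e^{O(d)})+U(\rho/2).$$
Choose $\xi_i\in\hat A$ with $\omega(z_i,\cdot)\in\xi_i\circ\pi+\cD(1)$. By Lemma \ref{few}, part (a) holds once the $\xi_i$ are added to $\alpha$.

Before adding them, identify the torsion subgroup of $A_\alpha$ with $A_0=\ker\alpha$. Let $A_1$ consist of the $a\in A_0$ for which $\omega(a,\cdot)$ vanishes on $A_0$. Let $A_2$ consist of the $a\in A_0$ for which it vanishes on all of $A_\alpha$. Lemma \ref{bias}, applied to the uniform measure on $A_0$, gives $|A_0/A_1|\leq1/\rho$. The group $A/A_0$ embeds in $\T^r$. So does $A_1/A_2$, because $A_\alpha/A_0\cong\Z^r$. It follows that $A/A_2$ has at most $2r+\log_2(1/\rho)=O(d)$ generators. Thus $A_2$ is the common kernel of $O(d)$ characters. Adding these to $\alpha$ as well, we obtain (b).
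\end{proof}

\subsection{Integration}

\begin{lemma}\label{integrate} There are a quadratic triple $(\alpha,\beta,Q)$ of rank $O(d)$, a character $\xi_0\in\hat A$ and a set $P'\subseteq P$ of density $e^{-O(d)}$ such that
$$\gamma(h)\circ\pi-\xi_0\circ\pi-\partial Q(\tilde h,\cdot)\in\cD(e^{O(d)})\qquad(h\in P').$$
\end{lemma}

\begin{proof} By Lemma \ref{global}(b), the alternating form $\omega$ is defined on the quotient of $A_\alpha$ by its torsion subgroup. This quotient is free of rank $r$. So it carries an alternating form $\omega'$ with $2\omega'=\omega$, whatever the parity of $|A|$. The form $b-\omega'$ is symmetric.

For $h\in P$ write $\omega(\tilde h,\cdot)=\chi_h+t_h\cdot\theta$ with $\chi_h\in\cF$ and $\|t_h\|_\infty\leq e^{O(d)}$. The character $\omega'(\tilde h,\cdot)-(t_h/2)\cdot\theta$ vanishes on the torsion subgroup, and its double is $\chi_h$. So it takes at most $2^r|\cF|$ values as $h$ varies, and it is constant on a set $P'$ of density $e^{-O(d)}$. Hence there is a $\xi_0\in\hat A$ with $\omega'(\tilde h,\cdot)\in\xi_0\circ\pi+\cD(e^{O(d)})$ for $h\in P'$. Together with (\ref{linear}) this is the required relation, with $b-\omega'$ in place of $\partial Q$.

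A symmetric bilinear form is a symmetric $2$-cocycle, so $b-\omega'$ defines an abelian extension of $A_\alpha$ by $\T$. The extension splits since $\T$ is divisible. This gives a function $Q$ with $\partial Q=b-\omega'$.

On $\Z^r$ the function $Q$ agrees modulo $1$ with a real polynomial $q$ of degree at most two, with coefficients $O(1)$ and $q(0)=0$. Replace $Q$ by $Q-q\circ\theta$. This changes $\partial Q(\tilde h,\cdot)$ only by an element of $\cD(O(r))$. Now $Q$ vanishes on $\Z^r$, and so $\partial Q(\cdot,e_i)=\beta_i\circ\pi$ for some $\beta_i\in\hat A$. Thus $(\alpha,\beta,Q)$ is a quadratic triple.
\end{proof}

\subsection{Proof of the polynomial inverse theorem}

\begin{proposition}\label{corr} There are a quadratic triple $(\alpha,\beta,Q)$ of rank $r=O(d)$ and a function $G:\T^r\to\mathbb{C}$, bounded by $1$ and with Lipschitz constant $e^{O(d)}$, such that
$$\bigl|\E_xf(x)e(-Q(\tilde x))\overline{G(\alpha(x))}\bigr|\geq e^{-O(d)}.$$
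\end{proposition}

\begin{proof} Take the triple from Lemma \ref{integrate}. Enlarge $\alpha$ by $\xi_0$ and by the coordinates of $\beta$, and extend $\beta$ by zeros. Let $\|a\|$ be the largest distance of a coordinate of $\alpha(a)$ from $0$ in $\T$. Put $g(x)=f(x)e(-Q(\tilde x))$.

Let $k(x,h)=\tilde x+\tilde h-\widetilde{x+h}\in\{0,1\}^r$. Then
$$Q(\widetilde{x+h})-Q(\tilde x)=Q(\tilde h)+\partial Q(\tilde h,\tilde x)-k(x,h)\cdot\beta(x+h).$$
So for $h\in P'$ we have $\Delta_hf(x)e(-\gamma(h)(x))=\Delta_hg(x)G_h(x)$, where
$$G_h(x)=e\bigl(Q(\tilde h)-k(x,h)\cdot\beta(x+h)-\xi_0(x)-t'_h\cdot\{\alpha(x)\}\bigr),\qquad\|t'_h\|_\infty\leq e^{O(d)}.$$

Let $\|a\|<1/2$, and let $v$ be the shortest vector in $\R^r$ above $\alpha(a)$. For uniform $x$ the value $\alpha_i(x)$ is uniform on a finite subgroup of $\T$ which contains $\alpha_i(a)$. Therefore
\begin{equation}\label{nojump}
\{\alpha(x+a)\}=\{\alpha(x)\}+v\quad\mbox{for all but at most } r\|a\|\,|A|\mbox{ values of }x.
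\end{equation}
If this equation holds at both $x$ and $x+h$, then $k(x+a,h)=k(x,h)$. It follows that
$$\E_x|G_h(x+a)-G_h(x)|\leq e^{O(d)}\|a\|.$$
Choose $\rho'=e^{-O(d)}$, smaller than $1/2$, so that the right side is at most $e^{-d}/2$ for $\|a\|\leq\rho'$. Let $\mu$ be the probability measure on $A$ proportional to $\max(0,1-\|a\|/\rho')$. Below, $a$ and $a'$ are independent with law $\mu$.

Shifting $x$ by $a$ in (\ref{freq}), we obtain $\E_x|\E_a\Delta_hg(x+a)|\geq e^{-d}/2$ for $h\in P'$. Consequently
\begin{align*}
e^{-O(d)}\leq\E_{h,x\in A}|\E_a\Delta_hg(x+a)|^2&=\E_{a,a'}\bigl|\E_xg(x+a)\overline{g(x+a')}\bigr|^2\\
&=\sum_{\chi\in\hat A}|\hat g(\chi)|^2\;\E_x\bigl|\E_ag(x+a)e(-\chi(x+a))\bigr|^2.
\end{align*}
In the last step we expanded one of the two conjugate factors in its Fourier series. Since $\sum|\hat g(\chi)|^2\leq1$, the average over $x$ in the last line is at least $e^{-O(d)}$ for some $\chi$. Replace $Q$ by $Q+\chi\circ\pi$, which still gives a quadratic triple, and change $g$ accordingly. The function $G_0(x)=\E_{a,a'}g(x+a-a')$ is then bounded by $1$ and satisfies
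$$(g,G_0)=\E_x|\E_ag(x+a)|^2\geq e^{-O(d)}.$$

Covering $[-\rho',\rho']^r$ by $4^r$ cubes of side $\rho'/2$ shows that
$$|\{a~|~\|a\|\leq\rho'\}|\leq4^r\,|\{a~|~\|a\|\leq\rho'/2\}|.$$
Hence for all $x,u\in A$,
$$|G_0(x+u)-G_0(x)|\leq\sum_a|\mu(a+u)-\mu(a)|\leq4^{r+1}\|u\|/\rho'.$$
So $G_0=G\circ\alpha$ for a function $G$ on $\alpha(A)$ with Lipschitz constant $e^{O(d)}$. Extend its real and imaginary parts to Lipschitz functions on $\T^r$, and compose with the nearest point projection onto the unit disc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}] Take the data of Proposition \ref{corr}, and let $\psi$ be the nil-morphism of Lemma \ref{nilmor}. After padding $\alpha$ and $\beta$ with zeros, we may assume that $r=O(d)$ depends only on $\delta$.

Let $q_i$ be the order of $\alpha_i$ and let $I=\prod_i[-\frac1{2q_i},1-\frac1{2q_i}]$. All the points $\{\alpha(x)\}$ lie in the interior of $I$. For any $\epsilon>0$, the proportion of $x$ for which $\{\alpha(x)\}$ has distance less than $\epsilon$ from the boundary $\partial I$ is at most $4r\epsilon$. Put
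$$G_1(x)=G(x)\min\bigl(1,{\rm dist}(x,\partial I)/\epsilon\bigr)\quad(x\in I),\qquad G_1(x)=0\quad(x\notin I).$$
The function
$$\phi(x,y,z)=\sum_{k\in\Z^r}e(z+y\cdot k)\,G_1(x+k)$$
on $N_r$ is bounded by $1$ and right invariant under $\Gamma_r$. It satisfies $\phi(\psi(a))=e(Q(\tilde a))G_1(\{\alpha(a)\})$. For a suitable $\epsilon=e^{-O(d)}$ we therefore have $|(f,\phi\circ\psi)|\geq e^{-O(d)}$.

Every point of $M_r$ has a representative with $x\in I$. There $\phi=e(z)G_1(x)$, and along a path of unit speed we have $|\dot x|\leq1$ and $|\dot z|\leq1+\sqrt r$. Moreover $\phi$ is continuous and vanishes above $\partial I$. Hence $\phi$ has Lipschitz constant $e^{O(d)}$. Dividing by this bound makes $\phi$ admissible, and leaves a correlation of $e^{-O(d)}=(\delta/2)^{O(1)}$.
\end{proof}

\subsection{Proof of the polynomial structure theorem}

Let $\cC_k$ be the set of functions $\phi\circ\psi$ on $A$, where $\psi$ is a quadratic nil-morphism into a Heisenberg product of dimension at most $k$ and $\phi$ is admissible. Note that $0\in\cC_0$, and that a pair of quadratic nil-morphisms is a quadratic nil-morphism into the product manifold.

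\begin{lemma}\label{decrement} Let $|f|\leq1$, $u\in\cC_k$ and $0<\delta\leq1$. There is a function $v\in\cC_{k+(2/\delta)^C}$ with $\|f-v\|_2\leq\|f-u\|_2$ and $\|f-v\|_{U_3}\leq\delta$.
\end{lemma}

\begin{proof} Assume that $\|f-u\|_{U_3}>\delta$. Theorem \ref{inverse}, applied to $(f-u)/2$, gives $w\in\cC_{O(\log(2/\delta))}$ with ${\rm Re}\,(f-u,w)\geq\eta$, where $\eta=(\delta/2)^{C}$. Let $s=\eta/8$, and let $u'$ be the pointwise projection of $(1-s^2)u+sw$ onto the unit disc. Since $(1-s^2)^2+s^2\leq1$, the function $u'$ comes from an admissible function on the product of the two manifolds. The projection does not increase the distance from $f$, so
$$\|f-u'\|_2^2\leq\|f-u\|_2^2-2s\eta+8s^2=\|f-u\|_2^2-\eta^2/8.$$
Replace $u$ by $u'$ and repeat. The process stops after at most $32/\eta^2$ steps.
\end{proof}

The first part of Theorem \ref{struct} is the case $u=0$ of the lemma.

For the second part let $E_i$ be the infimum of $\|f-u\|_2^2$ over $u\in\cC_{k_i}$. These numbers decrease and lie in $[0,1]$. So $E_i-E_{i+1}\leq\epsilon^2/8$ for some $i\leq8/\epsilon^2$. Choose $u\in\cC_{k_i}$ with $\|f-u\|_2^2\leq E_i+\epsilon^2/8$, and take $v$ from Lemma \ref{decrement} with $\delta=F(k_i)$. Then $(u+v)/2\in\cC_{k_{i+1}}$, and the parallelogram law gives
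$$\|u-v\|_2^2\leq4(E_i+\epsilon^2/8)-4E_{i+1}\leq\epsilon^2.$$
The required decomposition is $\phi\circ\psi=u$, $h=v-u$, $g=f-v$. \qed

\subsection{Sharpness of the dimension}

We prove Theorem \ref{sharp} by counting. Fix $m,n,\eta$, let $p$ be a large prime, and let $A=\F_p^m$. Choose a prime $q\in[p^{3/2},2p^{3/2}]$, and regard $Y=\{0,\dots,(p-1)/2\}^m$ as a subset of both $\Z^m$ and $A$. For each of the $q^{m(m+1)/2}$ quadratic forms $\Lambda$ on $\Z^m$ with coefficients in $q^{-1}\Z/\Z$, let $f_\Lambda=1_Ye(\Lambda)$. Additive quadruples in $Y$ modulo $p$ are additive quadruples in $\Z^m$. Hence $\|f_\Lambda\|_{U_3}=\|1_Y\|_{U_3}\geq2^{-m}$.

By Weyl's inequality, if $|\E_{x\in Y}e(\Lambda(x))|\geq\epsilon$, then for each coefficient $\lambda$ of $\Lambda$ there is a positive integer $k=O_\epsilon(1)$ such that $k\lambda$ is within $O_\epsilon(p^{-2})$ of an integer. For large $p$ this forces $\Lambda=0$. So the scalar products of distinct functions $f_\Lambda$ tend to $0$ uniformly as $p\to\infty$. By the Cauchy--Schwarz inequality it follows that, for large $p$, a function bounded by $1$ has correlation at least $\eta/2$ with only $O_\eta(1)$ of them.

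Next we count the quadratic nil-morphisms $\psi:A\to M_n$ with $\psi(0)=\Gamma_n$. The composition $\bar\psi$ of $\psi$ with the projection $M_n\to\T^{2n}$ is a homomorphism, so there are at most $p^{2nm}$ choices for it. Assume that $\bar\psi'=\bar\psi$. Then $\psi'(a)=s(a)\psi(a)$ for a unique function $s$ from $A$ to the center $\T$, and $s(0)=0$. The elements $n_a$ and $n'_a$ have the same image in $\T^{2n}$, so $n'_a=n_a(k,l,z)$ with $k,l\in\Z^n$. On the fiber above $(x,y)\in\T^{2n}$ the element $(k,l,z)$ acts as the central element $z+l\cdot x-k\cdot y$. Thus
$$s(a+b)-s(b)=\chi'_a(b)-\chi_a(b)+z+(l,-k)\cdot\bar\psi(b),$$
which is an affine function of $b$. As $p$ is odd, $s$ is a polynomial of degree at most two with coefficients in $p^{-1}\Z/\Z$. Altogether there are at most $p^{2nm+m(m+1)/2+m}$ such nil-morphisms.

An arbitrary quadratic nil-morphism is the left translate of one of these by an element $g$ of a fixed compact subset of $N_n$. The functions $x\mapsto\phi(gx)$, with $\phi$ admissible, are bounded by $1$ and equicontinuous. So they have a finite $\eta/2$-net in the supremum norm, whose size does not depend on $p$. If every $f_\Lambda$ had correlation at least $\eta$ with some $\phi\circ\psi$, we would get
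$$p^{3m(m+1)/4}\leq O_{n,\eta}\bigl(p^{2nm+m(m+1)/2+m}\bigr).$$
For large $p$ this contradicts $n<(m-3)/8$. \qed

\subsection{An inverse theorem on Bohr sets}

We end with the form of the inverse theorem used in \cite{GT,Ra}. A function from a subset of $A$ to $\T$ is {\bf locally quadratic} if its third difference vanishes on every parallelepiped whose eight vertices lie in that subset.

\begin{corollary}\label{bohr} Let $A$ be any finite abelian group, $|f|\leq1$ and $\|f\|_{U_3}\geq\delta>0$. There are $r\leq C\log(2/\delta)$ characters $\alpha_i$ and a radius $\rho\geq(\delta/2)^C$ with the following property. On the Bohr set
$$\mathcal{B}=\{a\in A~|~{\rm dist}(\alpha_i(a),0)\leq\rho\mbox{ for all }i\}$$
there are locally quadratic functions $q_x$, $x\in A$, such that
$$\E_{x\in A}\bigl|\E_{a\in\mathcal{B}}f(x+a)e(-q_x(a))\bigr|\geq(\delta/2)^C.$$
\end{corollary}

\begin{proof} Take the data of Proposition \ref{corr} and let $\rho<1/4$. For $a\in\mathcal{B}$ let $a^*\in A_\alpha$ be the lift with $\|\theta(a^*)\|_\infty\leq\rho$. This lifting preserves additive quadruples, so $q_x(a)=Q(\tilde x+a^*)$ is locally quadratic.

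Replace $x$ by $x+a$ in Proposition \ref{corr} and average over $a\in\mathcal{B}$. By (\ref{nojump}) and the Lipschitz bound on $G$, we can replace $Q(\widetilde{x+a})$ by $q_x(a)$ and $G(\alpha(x+a))$ by $G(\alpha(x))$, with a total error of $e^{O(d)}\rho$. A sufficiently small $\rho=e^{-O(d)}$ gives the result.
\end{proof}

\end{document}
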